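\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Benci--Cerami equation without smallness]{Infinitely many positive solutions \\ for the Benci--Cerami equation without smallness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite energy positive solutions of
$$-\Delta u+a(x)u=u^{\frac{N+2}{N-2}}\quad\text{in }\R^N,$$
where $N\ge4$, $a\in L^{N/2}(\R^N)$ and $-\Delta+a$ is coercive. Benci and Cerami found one solution when $a$ is nonnegative, bounded away from zero on a ball and small in $L^{N/2}$. We remove the smallness condition. Under a local positivity assumption, weaker than being bounded away from zero on a ball, there are infinitely many positive solutions. No symmetry, additional integrability or rate of decay is required. In particular, for continuous $a\in L^{N/2}(\R^N)$, a positive solution exists if and only if $-\Delta+a$ is coercive. The testing functions are chains of bubbles placed along circles, which are selected by means of Drury's inequality for the X-ray transform.
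\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the Sobolev critical equation
\begin{equation}\label{eq}
-\Delta u+a(x)u=u^{q-1},\qquad u>0,\qquad u\in D^{1,2}(\R^N),
\end{equation}
where $q=\frac{2N}{N-2}$ and $a\in L^{N/2}(\R^N)$. Solutions are understood in the weak sense, and positivity holds almost everywhere. They are, up to a factor, critical points of
$$Q(u):=\int_{\R^N}|\nabla u|^2+au^2\,dx\qquad\text{on}\qquad\Sigma:=\{u\in D^{1,2}(\R^N):|u^+|_q=1\}.$$
We say that $Q$ is \emph{coercive} if, for some $\kappa>0$,
\begin{equation}\label{coer}
Q(u)\ge\kappa\int_{\R^N}|\nabla u|^2dx\qquad\text{for all }u\in D^{1,2}(\R^N).
\end{equation}
This is automatic when $a\ge0$. If moreover $a\not\equiv0$, then $\inf_\Sigma Q$ equals the Sobolev constant $S$ and is not attained, so solutions have to be sought at higher levels. Compactness is lost at each of the levels $Sk^{2/N}$, $k\in\mathbb N$.

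Benci and Cerami \cite{BC} obtained a solution under three assumptions: $a\ge0$ is bounded away from zero near some point, $a\in L^s(\R^N)$ for all $s$ in an interval around $N/2$, and
\begin{equation}\label{small}
|a|_{N/2}<S\,(2^{2/N}-1).
\end{equation}
The role of \eqref{small} is to keep a minimax level between $S$ and $2^{2/N}S$. The problem we address is whether it can be dropped.

Large potentials have been treated under symmetry or regularity assumptions. For bounded potentials with symmetries, infinitely many solutions are constructed by finite dimensional reduction in \cite{CWY,PWY}, and in \cite{VW} when $N=4$. On closed manifolds, Bahri and Brezis \cite{BB} used the topological method of Bahri and Coron \cite{BaCo} to treat bounded potentials in dimensions $3$,~$4$ and~$5$. Very recently, Chen and Ma \cite{CM} proved in all dimensions that, for a smooth potential on a closed manifold, a positive solution exists exactly when the linear part has positive first eigenvalue. On the round sphere, this gives one solution of \eqref{eq} when $(1+|x|^2)^2a(x)$ extends smoothly to infinity. By contrast, the conformally invariant class $L^{N/2}$ allows singularities on a dense set, and its elements need not decay pointwise.

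Our only assumption besides coercivity is local:
\begin{equation}\label{H}\tag{H}
\text{there is an open ball $B$ such that $a\ge0$ on $B$ and }\int_B\frac{a(y)}{|x-y|^{2N-4}}\,dy=+\infty\text{ for all }x\in B.
\end{equation}
When $N\ge4$, it holds as soon as $a$ is bounded below by a positive constant on some ball. Our main result is

\begin{theorem}\label{thm1}
Let $N\ge4$ and $a\in L^{N/2}(\R^N)$. Assume that \eqref{coer} and \eqref{H} hold. Then \eqref{eq} has infinitely many solutions. More precisely, there is a sequence $(u_l)$ of solutions such that the fractional part of $S^{-N/2}\int_{\R^N}u_l^q\,dx$ is positive and tends to $0$.
\end{theorem}

Thus, for $N\ge4$, both \eqref{small} and the additional integrability can be deleted from the theorem of \cite{BC}, and the sign condition is needed only on one ball. We also obtain an exact criterion of solvability.

\begin{theorem}\label{thm2}
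Let $N\ge4$ and $a\in L^{N/2}(\R^N)$. Assume that $a$ is continuous on $\R^N$, or only that it is continuous at one point where it does not vanish. Then \eqref{eq} has a solution if and only if $Q$ is coercive.
\end{theorem}

\begin{remark}
Assumption \eqref{H} is much weaker than a positive lower bound on a ball. It holds for a residual set of potentials in the cone of nonnegative functions of $L^{N/2}(\R^N)$, whereas such lower bounds hold only on a meagre set. Indeed, for each $M$, the condition that the integral in \eqref{H} exceed $M$ on all of $\overline B$ is open, as one sees by truncating the kernel. It is also dense, since one can add a small multiple of $\mathbf 1_B$.
\end{remark}

\begin{remark}
We do not treat every $a\in L^{N/2}(\R^N)$. If $a\ge0$, the integral in \eqref{H} diverges at almost every point where $a>0$, but it can be finite on a dense set. Our proof does not cover this case. Nor does it cover $N=3$, where \eqref{H} never holds.
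\end{remark}

We shall construct, for all large $k=2^l$, a minimax level $c_k$ such that
\begin{equation}\label{strict}
Sk^{2/N}<c_k<S(k+1)^{2/N}.
\end{equation}
The difficulty is that a large potential raises the energy of each bubble, and these contributions add up. About $\eps^{-N}$ bubbles of size $\eps$ fit in the sphere $\Sp^N$, and their total contribution is not small. We therefore let the bubbles move only along the circles of a family which sweeps out $\Sp^N$. Only about $\eps^{-1}$ bubbles fit on a circle. The contribution of $a$ along a circle is then controlled by a Kakeya type maximal function, which is scale invariant precisely for $a\in L^{N/2}$. Drury's inequality \cite{Dr} provides a family for which it is small. This gives the upper bound in \eqref{strict}.

For the lower bound, we show that our family links with a manifold of configurations of $2^l$ points indexed by a binary tree. This manifold, and the parity count that goes with it, come from Gromov's proof of the waist inequality \cite{Gr}; see also \cite{Me,KHA}. The use of barycenter spaces goes back to \cite{BaCo}, and their topology is studied in \cite{KK}.

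Section \ref{S2} contains preliminary results. Section \ref{S3} is devoted to Theorem \ref{thm1}. We select the circles in Subsection \ref{S31} and estimate the testing functions in Subsection \ref{S32}. The linking structure is established in Subsection \ref{S33}, and the proof is completed in Subsection \ref{S34}. Theorem \ref{thm2} is proved in Section \ref{S4}.

\medskip
\noindent{\bf Notation:} We write $|\cdot|_s$ for the $L^s$ norm, $\|u\|=|\nabla u|_2$, and
$$\theta:=\frac2q=1-\frac2N\in(0,1).$$
The Sobolev inequality reads $S|u|_q^2\le\|u\|^2$. Distances on $\Sp^N\subset\R^{N+1}$ are chordal. Spaces of measures carry the weak topology. The letters $c$ and $C$ denote positive constants.

\section{Preliminary results}\label{S2}

Let $\pi:\R^N\to\Sp^N\setminus\{p\}$ be the inverse stereographic projection with pole $p$, and let $\varphi(x)=2/(1+|x|^2)$. Then
\begin{equation}\label{stereo}
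|\pi(x)-\pi(x')|^2=\varphi(x)\varphi(x')|x-x'|^2,\qquad|\pi(x)-p|^2=2\varphi(x).
\end{equation}
We identify $u\in H^1(\Sp^N)$ with $\varphi^{\frac{N-2}2}u\circ\pi\in D^{1,2}(\R^N)$. This identifies the corresponding measures $|u|^qd\xi$ and $|u|^qdx$, and
$$\|u\|^2=\int_{\Sp^N}|\nabla u|^2+\tfrac{N(N-2)}4u^2\,d\xi,\qquad Q(u)=\|u\|^2+\int_{\Sp^N}hu^2\,d\xi,$$
where $a=\varphi^2\,h\circ\pi$ and $|h|_{N/2}=|a|_{N/2}$. We are free to project back to $\R^N$ from another pole. This changes neither the problem nor the validity of \eqref{H}, which is a local condition.

The normalized extremals of the Sobolev inequality on $\Sp^N$ are
$$U_{\zeta,\eps}(\xi)=c_N\Big(\frac{\eps}{\eps^2+\frac14(1-\eps^2)|\xi-\zeta|^2}\Big)^{\frac{N-2}2},\qquad\zeta\in\Sp^N,\quad0<\eps\le1.$$
They satisfy $|U_{\zeta,\eps}|_q=1$, $\|U_{\zeta,\eps}\|^2=S$ and
\begin{equation}\label{bubble}
c\le U_{\zeta,\eps}(\xi)\Big(\frac{(\eps+|\xi-\zeta|)^2}{\eps}\Big)^{\frac{N-2}2}\le C,\qquad|\nabla U_{\zeta,\eps}(\xi)|\le\frac{C\,U_{\zeta,\eps}(\xi)}{\eps+|\xi-\zeta|}.
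\end{equation}
For a finite measure $\mu\ge0$ on $\Sp^N$, we define
$$u_{\mu,\eps}:=\Big(\int U_{\zeta,\eps}^q\,d\mu(\zeta)\Big)^{1/q},\qquad\text{so that}\qquad|u_{\mu,\eps}|_q^q=\mu(\Sp^N).$$
On probability measures, the map $(\mu,\eps)\mapsto u_{\mu,\eps}\in\Sigma$ is continuous, and $u_{\mu,\eps}^q\,d\xi\to\mu$ as $\eps\to0$, uniformly in $\mu$. The first point of the next lemma is a classical convexity property of the Dirichlet integral.

\begin{lemma}\label{L:sum}
\begin{enumerate}
\item[(i)] If $\mu=\sum_j\mu_j$ is a finite sum, then $u_{\mu,\eps}^2\le\sum_ju_{\mu_j,\eps}^2$ and $\|u_{\mu,\eps}\|^2\le\sum_j\|u_{\mu_j,\eps}\|^2$.
\item[(ii)] If $\mu$ has mass $\tau$ and is supported within distance $\eps$ of $\zeta$, then $u_{\mu,\eps}\le C\tau^{1/q}U_{\zeta,\eps}$ and $\|u_{\mu,\eps}\|^2\le C\tau^\theta$, where $C=C(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=u_{\mu,\eps}$ and $u_j=u_{\mu_j,\eps}$, so that $u^q=\sum u_j^q$. As $q>2$, we have $u^2\le\sum u_j^2$. H\"older's inequality gives
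$$|\nabla u|\le\sum(u_j/u)^{q-1}|\nabla u_j|\le\Big(\sum|\nabla u_j|^q\Big)^{1/q}\le\Big(\sum|\nabla u_j|^2\Big)^{1/2},$$
and (i) follows. In the situation of (ii), \eqref{bubble} gives $u\le C\tau^{1/q}U_{\zeta,\eps}$ and $|\nabla u|\le Cu/(\eps+|\xi-\zeta|)$. It remains to note that $\int U_{\zeta,\eps}^2(\eps+|\xi-\zeta|)^{-2}d\xi\le C$.
\end{proof}

The following lemma is a form of Struwe's global compactness theorem \cite{St}; see also \cite{BC}.

\begin{lemma}\label{L:PS}
Assume \eqref{coer}. If $Q$ restricted to $\Sigma$ has a Palais--Smale sequence at a level $d>0$, then
$$d^{N/2}=|u|_q^q+jS^{N/2},$$
where $j\ge0$ is an integer and $u$ is either zero or a solution of \eqref{eq}.
\end{lemma}

\begin{proof}
The sequence is bounded by \eqref{coer}, and its Lagrange multipliers tend to $d$. After multiplication by $d^{(N-2)/4}$, it becomes a Palais--Smale sequence $(v_n)$ for $I_a(v)=\frac12Q(v)-\frac1q|v^+|_q^q$ at the level $d^{N/2}/N$. Along a subsequence, $v_n\rightharpoonup u$ with $I_a'(u)=0$. Testing with $u^-$ shows that $u\ge0$, and $I_a(u)=|u|_q^q/N$. Since $-\Delta u+a^+u\ge0$, either $u=0$ or $u>0$ almost everywhere, by the strong maximum principle for locally integrable potentials \cite{BP}.

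Multiplication by $a$ is compact from $D^{1,2}(\R^N)$ to its dual. By the Brezis--Lieb lemma, $v_n-u$ is therefore a Palais--Smale sequence for $I_0$ at the level $d^{N/2}/N-I_a(u)$, and it tends weakly to zero. Its negative part tends strongly to zero. By Struwe's theorem for nonnegative sequences on $\Sp^N$ \cite[Chapter 3]{DHR}, this level is a nonnegative integer multiple of $S^{N/2}/N$.
\end{proof}

Finally, we recall three known results. For $e\in\Sp^{N-1}$ and $y\in e^\perp$, let $X_ef(y)=\int_\R f(y+se)\,ds$. Drury's inequality \cite{Dr} states that the X-ray transform maps $L^s(\R^N)$ into $L^t$ of the space of lines when $1\le t<N+1$ and $N/s=1+(N-1)/t$. For $s=N/2$ it reads
\begin{equation}\label{drury}
\int_{\Sp^{N-1}}\int_{e^\perp}|X_ef(y)|^{N-1}\,dy\,de\le C|f|_{N/2}^{N-1}.
\end{equation}
The Bianchi--Egnell inequality \cite{BE} states that, for $v\in D^{1,2}(\R^N)$,
\begin{equation}\label{BE}
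\|v\|^2-S|v|_q^2\ge c\inf_{\alpha,y,\eps}\|v-\alpha W_{y,\eps}\|^2,\qquad W_{y,\eps}(x)=c_N'\Big(\frac{\eps}{\eps^2+|x-y|^2}\Big)^{\frac{N-2}2},
\end{equation}
where $|W_{y,\eps}|_q=1$. Lastly, let $\mathcal B_k$ be the space of probability measures on a circle that are supported on at most $k$ points. By Carath\'eodory's theorem \cite{Ca}, the first $k$ Fourier coefficients map $\mathcal B_k$ homeomorphically onto the boundary of a convex body in $\mathbb C^k$. Hence $\mathcal B_k$ is homeomorphic to $\Sp^{2k-1}$; see also \cite{KK}.

\section{The case where \eqref{H} holds}\label{S3}

Throughout this section, the assumptions of Theorem \ref{thm1} are in force.

\subsection{A family of circles along which the potential is small}\label{S31}

We choose as pole $p$ a Lebesgue point of $|h|^{N/2}$. From now on, $x\in\R^N$ denotes the corresponding stereographic coordinate and $a=\varphi^2\,h\circ\pi$. Given $e\in\Sp^{N-1}$, we set
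$$\gamma_y:=\pi(y+\R e)\cup\{p\}\quad\text{for }y\in e^\perp,\qquad\gamma_\infty:=\{p\}.$$
Each $\gamma_y$ is a round circle or a point. For $\delta>0$, let
$$M(\delta):=\sup_{y\in e^\perp\cup\{\infty\}}\ \delta^{2-N}\int_{\{\dist(\xi,\gamma_y)\le\delta\}}|h|\,d\xi.$$

\begin{lemma}\label{L:kakeya}
For almost every $e$, the function $M$ is bounded and $M(\delta)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $A_0=\{|x|\le1\}$, let $A_j=\{2^{j-1}<|x|\le2^j\}$ for $j\ge1$, and put $a_j=|a|\mathbf 1_{A_j}$. The set $\pi(A_j)$ lies within distance $C2^{-j}$ of $p$. By the choice of $p$, we get $|a_j|_{N/2}\le C4^{-j}$. Thus \eqref{drury} implies that, for almost every $e$,
\begin{equation}\label{sumX}
\sum_{j\ge0}|X_ea_j|_{L^{N-1}(e^\perp)}<\infty.
\end{equation}
We fix such an $e$. By H\"older's inequality, the cap $\{|\xi-p|\le2\delta\}$ contributes to $M(\delta)$ at most a constant times the $L^{N/2}$ norm of $h$ on this cap, which tends to zero.

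Now let $\xi=\pi(x)$ lie outside the cap, with $x\in A_j$ and $\dist(\xi,\gamma_y)\le\delta$. There is $x'\in y+\R e$ with $|\xi-\pi(x')|\le\delta$. Then $|\pi(x')-p|\ge\frac12|\xi-p|$, and \eqref{stereo} gives $\varphi(x')\ge\frac14\varphi(x)$. Using \eqref{stereo} again,
$$|x-x'|\le2\delta/\varphi(x)\le2\cdot4^j\delta=:\delta_j.$$
Also $|h|\,d\xi=|a|\varphi^{N-2}dx$, and $\varphi\le C4^{-j}$ on $A_j$. So the contribution of these points is at most
$$C\delta_j^{2-N}\int_{\{y'\in e^\perp:\,|y'-y|\le\delta_j\}}X_ea_j(y')\,dy'\le C\Big(\int_{\{y'\in e^\perp:\,|y'-y|\le\delta_j\}}(X_ea_j)^{N-1}dy'\Big)^{\frac1{N-1}}.$$
For each $j$, this tends to zero with $\delta$, uniformly in $y$. We sum over $j$ and conclude by \eqref{sumX} and dominated convergence.
\end{proof}

We fix a direction $e$ as in Lemma \ref{L:kakeya}. With $\beta=\theta(N-1)>0$, we define
$$\eta(\eps):=\sup_{0<\eps'\le\eps}\ \sum_{i\ge0}2^{-i\beta}M(2^i\eps').$$
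This function is nondecreasing, and $\eta(\eps)\to0$ as $\eps\to0$.

\subsection{The energy of the testing functions}\label{S32}

\begin{lemma}\label{L:upper}
There is $C_0=C_0(N)$ with the following property. Let $0<\eps\le1$ satisfy $\eta(\eps)\le1$, and let $\mu$ be a probability measure on one of the sets $\gamma_y$. Then
\begin{enumerate}
\item[(i)] $Q(u_{\mu,\eps})\le C_0\eps^{-2/N}$;
\item[(ii)] $Q(u_{\mu,\eps})\le Sk^{2/N}+C_0\eta(\eps)k^{-\theta}$ if $\mu$ is supported on at most $k$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
All constants in this proof depend only on $N$. Let $\zeta_1,\dots,\zeta_n$ be a maximal $\eps$-separated subset of $\gamma_y$. Since $\gamma_y$ is a round circle or a point, any ball of radius $\rho\ge\eps$ contains at most $C\rho/\eps$ of these points. In particular $n\le C/\eps$. Put
$$G:=\Big(\sum_jU_{\zeta_j,\eps}^q\Big)^\theta,\qquad d(\xi):=\dist(\xi,\gamma_y).$$
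Summing over dyadic shells centered at $\xi$, we get from \eqref{bubble}
$$\sum_jU_{\zeta_j,\eps}^q\le C\eps^{N-1}(\eps+d)^{1-2N},\qquad\text{hence}\qquad G\le C\Big(\frac{\eps}{\eps+d}\Big)^\beta(\eps+d)^{2-N}.$$
Splitting $\Sp^N$ into the sets $\{d\le\eps\}$ and $\{2^{i-1}\eps<d\le2^i\eps\}$, $i\ge1$, we obtain
\begin{equation}\label{hG}
\int_{\Sp^N}|h|G\,d\xi\le C\eta(\eps).
\end{equation}

Let $\widetilde Q(u):=\|u\|^2+\int|h|u^2\ge Q(u)$. By Lemma \ref{L:sum}(i), the map $\mu\mapsto\widetilde Q(u_{\mu,\eps})$ is subadditive. Write $\mu=\sum_j\mu_j$, where $\mu_j$ has mass $\tau_j$ and is supported within distance $\eps$ of $\zeta_j$. As $U_{\zeta_j,\eps}^2\le G$, Lemma \ref{L:sum}(ii) and \eqref{hG} give
\begin{equation}\label{piece}
\widetilde Q(u_{\mu_j,\eps})\le C_1\tau_j^\theta.
\end{equation}
Therefore $Q(u_{\mu,\eps})\le C_1\sum\tau_j^\theta\le C_1n^{1-\theta}$, which proves (i).

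To prove (ii), fix $K=K(N)$ such that $C_1K^{\theta-1}\le S\theta$. Let
$$J=\{j:\tau_j>K/k\},\qquad\tau=\sum_{j\in J}\tau_j,\qquad\mu'=\sum_{j\notin J}\mu_j.$$
By \eqref{piece},
\begin{equation}\label{heavy}
\sum_{j\in J}\widetilde Q(u_{\mu_j,\eps})\le C_1(K/k)^{\theta-1}\tau\le S\theta k^{1-\theta}\tau.
\end{equation}
The measure $\mu'$ consists of at most $k$ atoms, whose masses $t_i$ have sum $1-\tau$. Lemma \ref{L:sum}(i) and concavity yield
\begin{equation}\label{light}
\|u_{\mu',\eps}\|^2\le S\sum t_i^\theta\le Sk^{1-\theta}(1-\tau)^\theta\le Sk^{1-\theta}(1-\theta\tau).
\end{equation}
Finally, $u_{\mu',\eps}^2\le C(K/k)^\theta G$ by Lemma \ref{L:sum}(ii), so that $\int|h|u_{\mu',\eps}^2\le C\eta(\eps)k^{-\theta}$. We add this to \eqref{heavy} and \eqref{light}. The terms in $\tau$ cancel, and (ii) follows.
\end{proof}

\subsection{The linking structure}\label{S33}

In this subsection $k=2^l$, $l\ge1$, is fixed.

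We first describe the parameters of the testing functions. Let $Y$ be a closed ball of dimension $N-1$. We identify its interior with $e^\perp$ and send its boundary to $y=\infty$. Regard $\R\cup\{\infty\}$ as a circle. The map $(y,s)\mapsto\pi(y+se)$ extends continuously to $Y\times(\R\cup\{\infty\})$, with value $p$ when $y$ or $s$ is infinite.

Let $\mathcal C_k$ be the cone over $\mathcal B_k$. It is a closed ball of dimension $2k$ with boundary $\mathcal B_k$. Joining each element of $\mathcal B_k$ linearly to a fixed probability measure, we associate continuously with each point of $\mathcal C_k$ a probability measure on $\R\cup\{\infty\}$. For
$$z=(y,w)\in\D:=Y\times\mathcal C_k,$$
let $\mu_z$ be the image under $s\mapsto\pi(y+se)$ of the measure associated with $w$. Thus $\D$ is a closed ball of dimension $2k+N-1$, and $\mu_z$ is a probability measure on $\gamma_y$ depending continuously on $z$. For $z\in\partial\D$, it is supported on at most $k$ points.

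Next we describe the configurations. By \eqref{H}, we can choose a ball $B(x_0,R)\subset B$ such that
\begin{equation}\label{smallball}
|a|_{L^{N/2}(B(x_0,R))}\le\kappa S/2.
\end{equation}
Let $\Omega=(\Sp^{N-1})^{k-1}$. The components $\omega_v$ of $\omega\in\Omega$ are indexed by the words $v$ of length $0,\dots,l-1$ in the letters $\pm1$. For each of the $k$ words $i=(i_1,\dots,i_l)$ of length $l$, put
$$x_i(\omega):=x_0+R\sum_{j=1}^l4^{-j}\,i_j\,\omega_{(i_1,\dots,i_{j-1})}.$$
Distinct points $x_i(\omega)$ are at distance at least $\frac43R4^{-l}$. With $r=R4^{-l-1}$, the balls $B_i:=B(x_i(\omega),2r)$ are therefore disjoint and contained in $B(x_0,R)$.

Let $\mathcal G$ be the automorphism group of the binary tree of words of length at most $l$. It has order $2^{k-1}$. An element $g$ sends the children $(v,\pm1)$ of $v$ to $(g(v),\pm s_g(v))$, where $s_g(v)=\pm1$. Setting $(g\omega)_{g(v)}=s_g(v)\omega_v$ defines an action on $\Omega$ such that $x_{g(i)}(g\omega)=x_i(\omega)$. This action is free because the points $x_i(\omega)$ are distinct.

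Fix a continuous function $\chi:\R^N\to[0,1]$, equal to $1$ on $B(0,r)$ and compactly supported in $B(0,2r)$. For a probability measure $\nu$ on $\Sp^N=\R^N\cup\{p\}$, we set
$$t_i:=\int\chi(x-x_i(\omega))\,d\nu,\qquad b_i:=\int\chi(x-x_i(\omega))\,(x-x_i(\omega))\,d\nu,$$
and we define
$$\Phi(\omega,\nu):=\Big((b_i)_i,\ \Big(t_i-\frac1k\sum_jt_j\Big)_i\Big),\qquad\Psi(\omega,\nu):=\int\min\Big\{r,\min_i|x-x_i(\omega)|\Big\}\,d\nu.$$
Both maps are continuous, and $\Psi$ is $\mathcal G$-invariant. The map $\Phi$ is equivariant, with values in a vector space $Z$ of dimension $Nk+k-1$ on which $\mathcal G$ acts by permuting the indices.

\begin{lemma}\label{L:link}
Let $z\mapsto\nu_z$ be a continuous map from $\D$ to the probability measures on $\Sp^N$, with $\nu_z=\mu_z$ on $\partial\D$. For every $\sigma\in(0,r)$ there is $(\omega,z)\in\Omega\times(\D\setminus\partial\D)$ such that
$$\Phi(\omega,\nu_z)=0\qquad\text{and}\qquad\Psi(\omega,\nu_z)=\sigma.$$
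\end{lemma}

\begin{proof}
We first find the zeros of $\Phi$ with $z\in\partial\D$ and $\Psi<r$. At such a zero, the $t_i$ are equal and $\sum t_i\ge1-\Psi/r>0$. Each of the $k$ balls $B_i$ thus contains exactly one atom of $\mu_z$, and $b_i=0$ places this atom at $x_i(\omega)$. Hence $\mu_z=\frac1k\sum\delta_{x_i(\omega)}$. In particular $\Psi=0$, and all the $x_i(\omega)$ lie on one line $y+\R e$.

Let $P$ be the orthogonal projection onto $e^\perp$. The linear map
\begin{equation}\label{haar}
\big(y,(P\omega_v)_v\big)\longmapsto\Big(y-R\sum_{j=1}^l4^{-j}\,i_j\,P\omega_{(i_1,\dots,i_{j-1})}\Big)_i
\end{equation}
is an isomorphism of $(e^\perp)^k$, since its coefficients form a Haar basis on $\{\pm1\}^l$. It follows that the zeros correspond exactly to $y=Px_0$ and $\omega_v=\pm e$ for every $v$. These $2^{k-1}$ zeros form a single $\mathcal G$-orbit.

Near one of them, $\Omega\times\partial\D$ has local coordinates $P\omega_v$, $y$, $s_i$ and $t_i$ with $\sum t_i=1$, where $\mu_z=\sum t_i\delta_{y+s_ie}$. In these coordinates,
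$$\Phi=\Big(\big(t_i(y+s_ie-x_i(\omega))\big)_i,\ (t_i-1/k)_i\Big).$$
The value of $\Phi$ determines the $t_i$, then $y$ and $\omega$ by \eqref{haar}, and then the $s_i$. So $\Phi$ is locally injective. As $\dim(\Omega\times\partial\D)=Nk+k-1=\dim Z$, its local degree is $\pm1$.

We now regard $\Phi(\omega,\nu_z)$ as a section of the vector bundle $(\Omega\times\D\times Z)/\mathcal G$ over the compact manifold with boundary $\mathcal M=(\Omega\times\D)/\mathcal G$. The rank of this bundle is $\dim\mathcal M-1$. Suppose that the section has no zero on $\{\Psi=\sigma\}$. Its zeros in the open set $\mathcal O=\{\Psi<\sigma\}$ then form a compact set. Exactly one of them lies on $\partial\mathcal M$, and it has odd local degree.

Approximate the section uniformly by a smooth one that is transverse to the zero section, both on $\mathcal M$ and on $\partial\mathcal M$. The zeros of the new section in $\mathcal O$ form a compact one-dimensional manifold with an odd number of boundary points. This is impossible. There is therefore a zero with $\Psi=\sigma$, and we have seen that it cannot lie on $\partial\mathcal M$.
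\end{proof}

The next lemma is the only place where the divergence of the integral in \eqref{H} is used.

\begin{lemma}\label{L:barrier}
There is $\sigma\in(0,r)$ such that, for all $\omega\in\Omega$ and all nonnegative $u\in\Sigma$,
$$\Phi(\omega,u^qdx)=0\ \text{ and }\ \Psi(\omega,u^qdx)=\sigma\quad\Longrightarrow\quad Q(u)\ge Sk^{2/N}+\sigma^N.$$
\end{lemma}

\begin{proof}
Otherwise there are sequences $\sigma_n\to0$, $\omega_n$ and $u_n$ which satisfy the two constraints and
\begin{equation}\label{contra}
Q(u_n)<Sk^{2/N}+\sigma_n^N.
\end{equation}
We omit the index $n$ and write $\nu=u^qdx$. We may assume that $x_i=x_i(\omega)$ converges to some $\bar x_i$. The constraints imply that $\nu\to\frac1k\sum\delta_{\bar x_i}$.

\smallskip
\emph{Step 1. Decomposition of $u$.} Let $w$ be equal to $u$ outside $\bigcup B_i$ and harmonic in each $B_i$, and let $w_i=(u-w)\mathbf 1_{B_i}\in H^1_0(B_i)$. The functions $w$ and $w_i$ are pairwise orthogonal in $D^{1,2}(\R^N)$. Put
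$$E:=\sum_i\int_{B_i}au^2\,dx\ge0,\qquad d_i:=\|w_i\|^2-S|w_i|_q^2\ge0.$$
By \eqref{coer} and \eqref{smallball},
\begin{equation}\label{decomp}
\begin{aligned}
Q(u)&=Q(w)-\sum_i\int_{B_i}aw^2\,dx+\sum_i\|w_i\|^2+E\\
&\ge\frac\kappa2\|w\|^2+\sum_id_i+E+S\sum_i|w_i|_q^2.
\end{aligned}
\end{equation}
In particular $\|w\|$ is bounded. The mean value property gives
\begin{equation}\label{harm}
|w|\le C\|w\|\quad\text{on }B(x_i,r).
\end{equation}
Since $\nu$ concentrates at the points $\bar x_i$, we deduce that $\liminf|w_i|_q^q\ge1/k$. Comparing \eqref{decomp} with \eqref{contra}, we find that $\|w\|$, $d_i$ and $E$ tend to zero and that $|w_i|_q^q\to1/k$. By \eqref{BE}, we can write
$$w_i=\alpha_iW_i+\rho_i,\qquad W_i=W_{y_i,\eps_i},\qquad\|\rho_i\|^2\le Cd_i.$$
Then $|\alpha_i|^q\to1/k$, and the concentration of $\nu$ forces $\eps_i\to0$ and $y_i\to\bar x_i$. We set
$$X:=\|w\|^2+\sum_id_i+E,$$
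so that $X\to0$.

\smallskip
\emph{Step 2. The potential dominates the tails of the bubbles.} On $B_i$ we have $a\ge0$ and $\alpha_iW_i=u-w-\rho_i$. Hence $\int_{B_i}aW_i^2\le CX$. On the other hand, by \eqref{H} and Fatou's lemma,
$$\eps_i^{2-N}\int_{B_i}aW_i^2\,dx=c\int_{B_i}\frac{a(x)\,dx}{(\eps_i^2+|x-y_i|^2)^{N-2}}\longrightarrow+\infty.$$
It follows that
\begin{equation}\label{tails}
\eps_i^{N-2}=o(X).
\end{equation}

\smallskip
\emph{Step 3. The estimate of $X$.} Since $u=w+\sum(\alpha_iW_i+\rho_i)$ and $q>2$,
\begin{equation}\label{outside}
\nu\Big(\R^N\setminus\bigcup_iB(x_i,r)\Big)\le C\Big(\|w\|^q+\sum_i\|\rho_i\|^q+\sum_i\eps_i^N\Big)=o(X).
\end{equation}
As the $t_i$ are equal, this gives $t_i\ge1/k-o(X)$. Next,
$$t_i\le\int_{B_i}|w_i+w|^q\le|w_i|_q^q+C\int_{B_i}W_i^{q-1}|w|+C\|\rho_i\|^{q-1}\|w\|+C\|w\|^q.$$
The last two terms are $o(X)$. Using \eqref{harm} on $B(x_i,r)$, H\"older's inequality elsewhere, and then \eqref{tails}, we get
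$$\int_{B_i}W_i^{q-1}|w|\le C\eps_i^{\frac{N-2}2}\|w\|=o(X).$$
Thus $|w_i|_q^q\ge1/k-o(X)$, and \eqref{decomp} yields $Q(u)\ge Sk^{2/N}+cX-o(X)$. In view of \eqref{contra}, we obtain $X\le C\sigma^N$. Together with \eqref{tails}, this shows that
\begin{equation}\label{final}
\sqrt X+\sum_i\eps_i=o(\sigma).
\end{equation}

\smallskip
\emph{Step 4. Conclusion.} We have $\int_{B_i}\big|u^q-|\alpha_i|^qW_i^q\big|\le C\sqrt X$ and $\int|x-y_i|W_i^q\,dx=C\eps_i$. So \eqref{final} gives
$$\int_{B_i}|x-y_i|\,d\nu=o(\sigma).$$
Since $b_i=0$ and $t_i\to1/k$, we deduce that $|x_i-y_i|=o(\sigma)$. Using also \eqref{outside}, we arrive at
$$\sigma=\Psi(\omega,\nu)\le\sum_i\int_{B_i}|x-x_i|\,d\nu+r\,\nu\Big(\R^N\setminus\bigcup_iB_i\Big)=o(\sigma),$$
which is a contradiction.
\end{proof}

\subsection{The minimax levels and the existence of solutions}\label{S34}

Let $\eps_k:=(C_0/S)^{N/2}/k$, with $C_0$ as in Lemma \ref{L:upper}. We take $k=2^l$ so large that $\eps_k\le1$ and $\eta(\eps_k)\le1$. Let $\sigma$ be given by Lemma \ref{L:barrier}, and fix $\eps_*\in(0,\eps_k)$ such that $C_0\eta(\eps_*)<\sigma^N$. We define
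$$\Gamma_k:=\{F\in C(\D,\Sigma):F(z)=u_{\mu_z,\eps_*}\text{ for }z\in\partial\D\},\qquad c_k:=\inf_{F\in\Gamma_k}\max_{z\in\D}Q(F(z)).$$

\begin{proposition}\label{P:levels}
It holds that
$$\max_{z\in\partial\D}Q(u_{\mu_z,\eps_*})<Sk^{2/N}+\sigma^N\le c_k\le Sk^{2/N}+C_0\eta(\eps_k)k^{-\theta}.$$
\end{proposition}

\begin{proof}
By Lemma \ref{L:upper}(ii) and the choice of $\eps_*$,
\begin{equation}\label{collar}
Q(u_{\mu_z,\eps})<Sk^{2/N}+\sigma^N\qquad\text{for }z\in\partial\D\text{ and }0<\eps\le\eps_*.
\end{equation}
This contains the first inequality.

To prove the last one, we identify $\D$ with
$$(\D\times\{\eps_k\})\cup(\partial\D\times[\eps_*,\eps_k]),$$
in such a way that $z\in\partial\D$ corresponds to $(z,\eps_*)$. The map $(z,\eps)\mapsto u_{\mu_z,\eps}$ then belongs to $\Gamma_k$. On the first piece, Lemma \ref{L:upper}(i) gives $Q\le C_0\eps_k^{-2/N}=Sk^{2/N}$. On the second piece, Lemma \ref{L:upper}(ii) gives the required bound.

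Finally, let $F\in\Gamma_k$ and consider the probability measures $(F(z)^+)^qdx$, $z\in\D$. We attach the collar $\partial\D\times[0,\eps_*]$ to $\D$. On it we use the measures $u_{\mu_z,\eps}^qdx$ for $\eps>0$, and $\mu_z$ for $\eps=0$. This produces a continuous family as in Lemma \ref{L:link}, so there is an interior point at which $\Phi=0$ and $\Psi=\sigma$ for some $\omega$. By Lemma \ref{L:barrier} and \eqref{collar}, this point is not in the collar. It is therefore a point $z$ of the original ball, and
$$Q(F(z))\ge Q(F(z)^+)\ge Sk^{2/N}+\sigma^N.$$
Here the first inequality holds because $Q(F(z)^-)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Write $(c_k/S)^{N/2}=k+\vartheta_k$. Proposition \ref{P:levels} gives
$$0<\vartheta_k\le k\Big(1+\frac{C_0\eta(\eps_k)}{Sk}\Big)^{N/2}-k\le C\eta(\eps_k).$$
Hence $\vartheta_k\to0$ as $k=2^l\to\infty$, and \eqref{strict} holds for large $l$.

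By Proposition \ref{P:levels}, the level $c_k$ is strictly above the boundary values. The minimax principle \cite[Theorem 3.2]{Gh} provides a Palais--Smale sequence for $Q$ restricted to $\Sigma$ at this level. By Lemma \ref{L:PS}, there is $u_l$, either zero or a solution of \eqref{eq}, such that
$$S^{-N/2}|u_l|_q^q\in\vartheta_k+\mathbb Z.$$
For large $l$ we have $0<\vartheta_k<1$, so that $u_l\ne0$ and the fractional part of $S^{-N/2}|u_l|_q^q$ equals $\vartheta_k$. Since these numbers are positive and tend to zero, infinitely many of the $u_l$ are distinct.
\end{proof}

\section{The case of a potential continuous at one point}\label{S4}

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume first that $Q$ is coercive. If $a\equiv0$, a multiple of $W_{0,1}$ is a solution. Otherwise, $a$ is continuous at a point where it does not vanish. So there is a ball on which either $a\ge c$ or $a\le-c$, for some $c>0$.

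In the first case \eqref{H} holds, because $2N-4\ge N$, and Theorem \ref{thm1} applies. In the second case, the truncated bubbles of Brezis and Nirenberg \cite{BN}, supported in this ball, show that $d:=\inf_\Sigma Q<S$; here we use $N\ge4$. Also $d>0$ by \eqref{coer}. Ekeland's principle gives a Palais--Smale sequence at the level $d$. In Lemma \ref{L:PS} we must have $j=0$ and $u\ne0$, so $u$ solves \eqref{eq}.

Conversely, let $u$ be a solution of \eqref{eq}. For $\phi\in C_c^\infty(\R^N)$ and $\delta>0$, we test the equation with $\phi^2/(u+\delta)$. Using the pointwise inequality $\nabla u\cdot\nabla\big(\phi^2/(u+\delta)\big)\le|\nabla\phi|^2$ and letting $\delta\to0$, we obtain
$$Q(\phi)\ge\int_{\R^N}u^{q-2}\phi^2\,dx.$$
By density this holds for all $\phi\in D^{1,2}(\R^N)$, so $Q(\phi)>0$ whenever $\phi\ne0$.

If \eqref{coer} failed, there would be $\phi_n\rightharpoonup\phi$ with $\|\phi_n\|=1$ and $Q(\phi_n)\to0$. The potential term is weakly continuous, hence $\int a\phi^2=-1$. Then $\phi\ne0$ and $Q(\phi)\le0$, a contradiction.
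\end{proof}

\end{document}
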